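\documentclass[letterpaper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{Algorithms for Meeting Deadlines in Heterogeneous Data Centers:\\ $\Theta(\log\log m)$ Copies of Each Server Are Necessary and Sufficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A data center saves energy by running few servers, but it must finish its jobs on time without knowing which jobs come next. For identical servers, the spare capacity this requires is the subject of online machine minimization. Im, Moseley, Pruhs and Stein (2017) showed that a factor of $O(\log\log m)$ suffices for $m$ identical servers.

We determine the answer for heterogeneous servers, where every job may have a different speed on every server. We give a deterministic online algorithm that meets all deadlines with $O(\log\log m)$ copies of each server whenever the jobs can be scheduled offline on the $m$ given servers. The copies are no faster than the originals, and the bound does not depend on the number of jobs, their sizes or their speeds. We also prove that more than $\frac18\log\log m$ copies are necessary, even with randomization. The bound is therefore tight up to a constant factor.
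\end{abstract}

\section{Introduction}

Idle servers draw much of their peak power, so an energy-aware data center gets by with as few servers as it can. Albers and Quedenfeld~\cite{AQa} studied this right-sizing problem for $d$ server types and proved that the best deterministic competitive ratio is $2d$. In their model, the input states how many servers are needed in each time slot. This presumes that work is processed when it arrives and that all servers are equally good at it.

In general neither is true. Many jobs only have to finish by a deadline, and, as noted in~\cite{AQa}, a GPU is fast for some jobs and slow for others. The required capacity then depends on scheduling decisions that are made online. Before asking which servers to power down, one has to know how many are needed to meet the deadlines at all. For identical servers the two questions are closely tied: a constant competitive ratio exists for one exactly if it exists for the other~\cite{Bid}. We answer the capacity question for heterogeneous servers.

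\textbf{Problem Formulation.}
There are $m$ servers. Job $j$ has a size $p_j>0$, an integral release time $r_j$, an integral deadline $e_j$ and a speed $s_{ij}\ge 0$ on each server $i$. Its \emph{window} is $I_j=[r_j,e_j)$, of length $L_j$. Running on server $i$ for time $\tau$ completes $s_{ij}\tau$ units of the job. Jobs may be preempted and migrated at any moment. A server runs one job at a time, and a job runs on one server at a time. A finite set of jobs is \emph{feasible} if all of them can be completed within their windows. This is the standard model of unrelated machines.

An online algorithm learns the data of job $j$ at time $r_j$. It is given $C$ \emph{copies} of each server and must meet all deadlines of every feasible instance. We ask for the smallest possible $C$. For identical servers this is online machine minimization with known optimum.

\textbf{Our contribution.}
We show that the smallest possible $C$ is $\Theta(\log\log m)$. For comparison, sending each job to its fastest server and applying the algorithm of Im et al.~\cite{IMPS} needs $O(m\log\log m)$ copies. We are not aware of a better previous bound in terms of $m$.

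In Section~\ref{sec:structure}, we prove that extra copies reduce the time that jobs must spend idle or on slow servers, at an exponential rate. A polylogarithmic loss in this time can thus be absorbed by $O(\log\log m)$ copies.

In Section~\ref{sec:budget}, we give an online rule that respects a family of budgets up to a factor of $O(\log m)$, however many jobs and time scales there are.

In Section~\ref{sec:alg}, we present the algorithm. The main obstacle is that a job has no fixed laxity. How long it may wait depends on how much time it gets on fast servers, and the algorithm does not know which jobs should get that time. We let jobs fall behind on credit and repay later. Close to a deadline there is no time left to repay. We therefore rehearse the end of each window in advance and pay for it beforehand, on $O(\log\log m)$ time scales.

In Section~\ref{sec:lower}, we prove the matching lower bound.

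\textbf{Related work.}
Lin et al.~\cite{LWAT} introduced right-sizing with switching costs for identical servers. Albers and Quedenfeld treated heterogeneous servers with constant~\cite{AQa} and load-dependent~\cite{AQb} operating costs. In these papers, work cannot be deferred. Power management with deadlines on identical servers was studied offline by Antoniadis et al.~\cite{AGKK} and online by Bidlingmaier~\cite{Bid}.

Online machine minimization goes back to Phillips et al.~\cite{PSTW}, whose bound is logarithmic in the ratio of job sizes. Extra servers are a weaker resource than extra speed, because they do not let a late job catch up. The first bounds depending only on $m$ are due to Chen, Megow and Schewior~\cite{CMS}, who reached $O(\log m)$. Azar and Cohen~\cite{AC} improved this to $O(\log m/\log\log m)$, and Im et al.~\cite{IMPS} to $O(\log\log m)$. All of these results concern identical servers. We use the last one as a subroutine.

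Several of our ingredients have earlier sources. Trading laxity against servers appears in~\cite{CMS,AC,IMPS}, and doubly exponential laxity classes appear in~\cite{IMPS}. Lemma~\ref{lem:dilate} is a form of Riesz's rising sun lemma~\cite{Riesz}. Running a job at its average rate is an idea of Yao et al.~\cite{YDS}. Section~\ref{sec:budget} builds on multiplicative weights~\cite{AHK}, and it uses a negative term in the regret to pay for other learners, in the spirit of~\cite{ALNS}. The lower bound narrows down a set of candidate servers, as in online load balancing~\cite{ANR}.

\section*{Notation}
Let $[k]=\{1,\dots,k\}$ and $[k]_0=\{0,\dots,k\}$. Logarithms have base $2$. We write $\|x\|$ for the sum of the entries of a nonnegative vector and $|T|$ for the measure of a set of times. All functions of time are step functions. Job $j$ is \emph{alive} during $I_j$. The \emph{length order} sorts jobs by $L_j$, with ties broken by order of arrival.

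We add a server $0$ with speed $0$ and unlimited capacity, which represents idling. A \emph{fractional schedule on $C$ copies} gives each alive job a probability vector $x_j(t)$ over $[m]_0$ such that $\sum_j x_{ij}(t)\le C$ for $i\in[m]$. It suffices to construct such a schedule. Indeed, no job arrives inside a unit time slot, so the fractional schedule for a slot can be computed when the slot begins. Average it over the slot and split it evenly among the copies. The resulting matrix has row and column sums at most $1$. It is thus a convex combination of matchings, which we execute one after another~\cite{LL}.

For the upper bound we assume that $m$ exceeds a suitable constant, adding servers of speed $0$ if necessary. Let $H_0$ be the least power of two that is at least $16\log\log m$, and let $H_a=2^aH_0$. Let $A$ be the least index with $H_A\ge 8\log m$, and put $\Lambda=2^{H_A}$. Then $H_0+A=O(\log\log m)$ and $m^8\le\Lambda\le m^{16}$. Appendix~\ref{sec:var} lists the main variables.

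\section{Structure of Optimal Schedules}\label{sec:structure}

By scaling each job we may assume that $\max_i s_{ij}=1$. We also replace all speeds below $1/m$ by $0$. This costs one extra copy: work done at such a speed can be moved to the job's fastest server, where it takes less than a $1/m$ fraction of the time. Fix a fractional schedule $x^*$ on two copies that gives each job exactly $p_j$ units of work and uses no server $i\ge1$ at speed $0$. It appears only in the analysis.

Let $\delta_j=p_j/L_j\le1$ be the \emph{density} of job $j$, and let $\bar x_j$ be the average of $x^*_j$ over $I_j$. For every interval $W$ and every $i\in[m]$,
\begin{equation}\label{eq:vol}
\sum_{j:I_j\subseteq W}\bar x_{ij}L_j\le 2|W|
\qquad\text{and}\qquad
\sum_{j:I_j\subseteq W}\delta_jL_j\le 2m|W|.
\end{equation}
For $i\in[m]_0$, define the \emph{surplus} $s^+_{ij}=\max\{s_{ij}-\delta_j,0\}$ and the \emph{shortfall} $s^-_{ij}=\max\{\delta_j-s_{ij},0\}$. The average speed of job $j$ in $x^*$ is $\delta_j$, so we can define
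\[
u_j\coloneqq\ip{s^+_j}{\bar x_j}=\ip{s^-_j}{\bar x_j}.\]
Let $\bar x^+_j$ be the restriction of $\bar x_j$ to the servers with $s_{ij}>\delta_j$.

We begin with a way to enlarge sets of times. Let $T$ be a finite union of bounded intervals and let $\rho>1$. Consider a queue that receives work at rate $\rho$ during $T$ and is served at rate $1$. It is nonempty on
\[
T^{\rightarrow}=\{t: \rho\,|T\cap[t',t]|>t-t'\text{ for some }t'<t\}.
\]
Define $T^{\leftarrow}$ in the same way with time reversed. Put $T^\rho=T^\rightarrow\cup T^\leftarrow$ and $T^1=T$.

\begin{lemma}\label{lem:dilate}
The map $T\mapsto T^\rho$ preserves inclusion, $|T^\rho|\le2\rho|T|$, and every interval $J$ satisfies $|T^\rho\cap J|\ge\min\{|J|,\rho|T\cap J|\}$.
\end{lemma}

\begin{proof}
Let $\rho>1$. Monotonicity follows from the definition. Each queue is busy for exactly $\rho|T|$ time, which gives the second claim. For the third, suppose that some $t\in J$ lies outside $T^\rho$. The forward queue is empty at $t$, so the work that arrived in $J$ before $t$ was served in $J$ before $t$. The backward queue gives the same statement for the part of $J$ after $t$. Adding both yields $|T^\rho\cap J|\ge\rho|T\cap J|$.
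\end{proof}

The next lemma converts copies into smaller losses. An \emph{item} $k$ has an interval $J_k$, a mass $\mu_k$ and a loss $c_k(i)\ge0$ for each $i\in[m]_0$. A \emph{placement on $C$ copies} gives it a probability vector $x_k(t)$ for $t\in J_k$ such that $\sum_k\mu_kx_{ik}(t)\le C$ for $i\in[m]$. The total loss of item $k$ is $\int_{J_k}\ip{c_k}{x_k}$.

\begin{lemma}[Tightening]\label{lem:tight}
Let $0<\epsilon\le1/4$. Suppose that in some placement on $C$ copies, each item $k$ has total loss at most $b_k$ and spends at most $\epsilon|J_k|$ time on servers with positive loss. Then for every integer $q\ge1$, there is a placement on $(4q+2)C$ copies in which each item has total loss at most $(2\epsilon)^qb_k$.
\end{lemma}

\begin{proof}
Cut time at the endpoints of the intervals. A placement that is constant on the resulting pieces is a solution of a finite linear program. Take weights $w_k\ge0$ and step functions $y_i\ge0$ of bounded support with $y_0=0$, and put $F_k(t)=\min_{i\in[m]_0}(w_kc_k(i)+y_i(t))$. By Farkas' lemma, it suffices to show that always
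\begin{equation}\label{eq:farkas}
\sum_k\mu_k\int_{J_k}F_k\le(4q+2)C\sum_i\int y_i+(2\epsilon)^q\sum_k\mu_kw_kb_k .
\end{equation}
For $h\in[q]_0$, let $\rho_h=(2\epsilon)^{-h}$, and define $y^h_i$ by $\{y_i^h>z\}=\{y_i>z\}^{\rho_h}$ for $z\ge0$. By Lemma~\ref{lem:dilate}, $\int y^h_i\le2\rho_h\int y_i$.

Fix an item and drop its index. Let $x$ be its vector in the given placement. For $z\ge0$, let $T=\{t\in J:F(t)>z\}$. For all $t\in T^{\rho_h}$ and all $i$, we have
\begin{equation}\label{eq:level}
wc(i)+y^h_i(t)>z .
\end{equation}
This is clear if $wc(i)>z$. Otherwise it follows from $T\subseteq\{y_i>z-wc(i)\}$ and monotonicity.

Suppose that $1/\rho_{h+1}<|T|/|J|\le1/\rho_h$ for some $h<q$. Then $|T^{\rho_h}\cap J|\ge\rho_h|T|>2\epsilon|J|$. So the item spends at least half of $T^{\rho_h}\cap J$ on servers with loss $0$, and \eqref{eq:level} gives
\[
|T|\le\frac2{\rho_h}\int_J\sum_ix_i\,\mathbf 1[y^h_i>z].
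\]
In the remaining case, $|T|/|J|\le1/\rho_q$. Then $|T^{\rho_q}\cap J|\ge\rho_q|T|$, and \eqref{eq:level} gives
\[
|T|\le\frac1{\rho_q}\int_J\sum_ix_i\,\mathbf 1[wc(i)+y^q_i>z].
\]
In every case $|T|$ is at most the sum of these $q+1$ bounds. Integrating over $z$ yields
\[
\int_JF\le\sum_{h<q}\frac2{\rho_h}\int_J\ip{x}{y^h}+\frac1{\rho_q}\Big(wb+\int_J\ip{x}{y^q}\Big).
\]
Multiply by the masses and sum over the items. Since $\sum_k\mu_k\int_{J_k}\ip{x_k}{y^h}\le 2\rho_hC\sum_i\int y_i$, we obtain~\eqref{eq:farkas}.
\end{proof}

We will often need the special case of a single server.

\begin{lemma}\label{lem:single}
Consider a sequence of items with masses $\mu_k$ and intervals $J_k$, and let $0<\epsilon\le1/4$. Suppose that for each $k$, the items $1,\dots,k$ whose intervals contain $t$ have total mass above $C$ for at most an $\epsilon$ fraction of the times $t\in J_k$. Then for every integer $q\ge1$, there are functions $\chi_k\colon J_k\to[0,1]$ with $\sum_k\mu_k\chi_k(t)\le(4q+2)C$ and $\int_{J_k}(1-\chi_k)\le(2\epsilon)^q|J_k|$.
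\end{lemma}

\begin{proof}
Place item $k$ on the server whenever the stated mass is at most $C$, and let it idle with loss $1$ otherwise. This uses $C$ copies. Apply Lemma~\ref{lem:tight}.
\end{proof}

The following lemma provides the offline schedules with which we will compare our algorithm. In part (a), jobs almost always run at their average rates. In part (b), they almost never have a large shortfall.

\begin{lemma}\label{lem:offline}
\begin{enumerate}
\item[(a)] For $i\in[m]$, there are functions $\chi_{ij}\colon I_j\to[0,1]$ with $\sum_j\bar x_{ij}\chi_{ij}(t)=O(H_0)$ and $\int_{I_j}(1-\chi_{ij})\le2^{-5H_0}L_j$.
\item[(b)] For each $a\in[A]_0$, there is a fractional schedule on $52$ copies in which job $j$ spends at most $2^{-6H_a}L_j$ time on servers $i\in[m]_0$ with $s^-_{ij}>2^{H_a}u_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $i$, take the jobs in length order and give them the masses $\bar x_{ij}$. The jobs up to $j$ that meet $I_j$ lie in an interval of length $3L_j$. By~\eqref{eq:vol}, their alive mass integrates to at most $6L_j$. So it exceeds $24$ on at most a quarter of $I_j$. Apply Lemma~\ref{lem:single} with $q=5H_0$.

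(b) Give these servers loss $1$ and all others loss $0$. By Markov's inequality, $x^*$ uses them for at most $2^{-H_a}L_j$ time. Apply Lemma~\ref{lem:tight} with $\epsilon=2^{-H_a}$ and $q=6$.
\end{proof}

\section{Online Budgeting}\label{sec:budget}

Multiplicative weights can keep many budgets at once, at a loss that is logarithmic in their number. We need a version in which the number of jobs does not appear.

A \emph{budgeting game} has a parameter $\Gamma\ge4$, which is a power of two. Each job has an \emph{importance} $\varphi_j\in(0,1]$, and $\sum_{j:I_j\subseteq W}\varphi_jL_j\le\Gamma|W|$ holds for all intervals $W$. Let $\ell_j$ be the least power of two that is at least $L_j$. Let $r'_j$ be the least multiple of $\ell_j/\Gamma$ that is at least $r_j$. Job $j$ is \emph{active} during $[r'_j,e_j)$. Note that $r'_j-r_j<2L_j/\Gamma$.

Each job owns at most $\Gamma$ \emph{accounts}, and account $\alpha$ has a budget $b_\alpha>0$. At each time we choose a point of a nonempty compact set. This choice charges each account $\alpha$ of an active job $j$ at a rate in $[0,\Gamma b_\alpha/L_j]$. The set and the continuous rate functions do not depend on our earlier choices in the game. They change finitely often and are known one slot at a time. A \emph{witness} is an offline sequence of choices that charges each account at most its budget.

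Our rule is the following. Split each account into at most two by cutting its active interval at a multiple of $\ell_j$. Both parts keep the budget, and they inherit $\varphi_\alpha=\varphi_j$ and $\ell_\alpha=\ell_j$. Let $I_\alpha$ be the interval in which part $\alpha$ runs, and let $c_\alpha\le2\Gamma$ be its charge rate multiplied by $\ell_\alpha/b_\alpha$. Order the accounts by starting time, with larger $\ell_\alpha$ first in case of ties. Put $V=12\Gamma^3$. When $\alpha$ starts, it receives the weight
\[
w_\alpha=\frac{\Pi_\alpha}{4V},\qquad\text{where }\Pi_\alpha=1+\sum_{\beta\text{ earlier and still running}}\varphi_\beta w_\beta .
\]
Cut time into steps in which the data of the game are constant and whose length $\tau$ is at most $\ell_\alpha/\Gamma$ for all running accounts. In each step, make a choice that minimizes $\sum_\alpha\varphi_\alpha w_\alpha c_\alpha$. Afterwards multiply $w_\alpha$ by $1+c_\alpha\tau/(2\ell_\alpha)$. Let $\Omega=\sum_\alpha\varphi_\alpha w_\alpha$, summed over the running accounts.

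\begin{lemma}\label{lem:budget}
Suppose that a witness exists and that
\begin{equation}\label{eq:dom}
w_\alpha\le\Gamma\Omega\quad\text{in every step in which $\alpha$ is charged.}
\end{equation}
Then the rule charges each account at most $B(\Gamma)=O(\log\Gamma)$ times its budget. Condition~\eqref{eq:dom} holds automatically if all importances are $1$.
\end{lemma}

\begin{proof}
We first claim that for every account $\alpha$,
\begin{equation}\label{eq:star}
\sum_{\beta\text{ later than }\alpha,\text{ starting in }I_\alpha}\varphi_\beta\ell_\beta\le V\ell_\alpha .
\end{equation}
If such a $\beta$ starts together with $\alpha$, then $\ell_\beta\le\ell_\alpha$. Otherwise it starts at a multiple of $\ell_\beta/\Gamma$ that is not a multiple of $\ell_\alpha$, so $\ell_\beta\le\Gamma\ell_\alpha$. The windows of the owners thus lie in an interval of length $3\Gamma\ell_\alpha$. Each owner has at most $2\Gamma$ accounts, each with $\ell_\beta\le2L_j$. This proves~\eqref{eq:star}.

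Fix $\alpha$, write $\ell=\ell_\alpha$ and $\Pi=\Pi_\alpha$, and consider the accounts $\beta$ that run during $I_\alpha$. Let $w^-_\beta$ and $w^+_\beta$ be their weights at the beginning and the end of $I_\alpha\cap I_\beta$. Call $\beta$ \emph{far} if it is earlier than $\alpha$ and $\ell_\beta>2\Gamma\ell$, and \emph{near} otherwise. A far account satisfies $w^+_\beta\le\exp(\Gamma\ell/\ell_\beta)\,w^-_\beta\le2w_\beta^-$. Hence $\sum_{\text{far}}\varphi_\beta w^+_\beta\le2\Pi$. Let $S=\sum_{\text{near}}\varphi_\beta\ell_\beta w^+_\beta$.

During $I_\alpha$, the weighted charge of the rule is at most that of the witness. By the update formula, the former is at least $\sum_{\text{near}}2\varphi_\beta\ell_\beta(w^+_\beta-w^-_\beta)$. The witness has $\int c_\beta\le\ell_\beta$ and $c_\beta\le2\Gamma$, so the latter is at most $S+4\Gamma\ell\Pi$. Therefore
\begin{equation}\label{eq:S}
S\le2\sum_{\text{near}}\varphi_\beta\ell_\beta w^-_\beta+4\Gamma\ell\Pi .
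\end{equation}
The account $\alpha$ and the earlier near accounts contribute at most $3\Gamma\ell\Pi$ to this sum. The later accounts contribute $\sum\varphi_\beta\ell_\beta\Pi_\beta/(4V)$. Expand each $\Pi_\beta$ and exchange the order of summation. By~\eqref{eq:star} for $\alpha$, the constant $1$ and the far accounts add at most $(1+2\Pi)V\ell$ to $\sum\varphi_\beta\ell_\beta\Pi_\beta$. By~\eqref{eq:star} for each near account, the near accounts add at most $VS$. So the later accounts contribute at most $(3\ell\Pi+S)/4$. Now~\eqref{eq:S} gives $S\le21\Gamma\ell\Pi$, and hence
\[
\int_{I_\alpha}\Omega\le S+2\ell\Pi\le23\Gamma\ell\Pi .
\]

The steps with $\Omega>23\Gamma^2\Pi$ therefore have total length at most $\ell/\Gamma$, and they add at most $2\ell$ to $\int c_\alpha$. By~\eqref{eq:dom}, in the other steps $\alpha$ is charged only while $w_\alpha\le23\Gamma^3\Pi$. This is $92V\Gamma^3$ times its initial weight. An update multiplies $w_\alpha$ by at least $2^{c_\alpha\tau/(2\ell)}$, and its exponent is at most $1$. Thus these steps add at most $2\ell(\log(92V\Gamma^3)+1)$. Altogether $\int c_\alpha=O(\ell\log\Gamma)$.
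\end{proof}

\section{Deterministic Online Algorithm}\label{sec:alg}

Let $N=12m^2\Lambda$, let $\Gamma$ be the least power of two that is at least $2N\Lambda^3$, and let $B=B(\Gamma)=O(\log m)$. As $m$ is large, we have
\begin{equation}\label{eq:slack}
2^{H_0/8}\ge\log^2m\ge100B .
\end{equation}
Unless stated otherwise, games use this $\Gamma$ and importance $1$.

A job is \emph{light} if $\delta_j\le1/(2m)$ and \emph{heavy} otherwise. By~\eqref{eq:vol},
\begin{equation}\label{eq:heavy}
\sum_{j\text{ heavy},\,I_j\subseteq W}L_j\le4m^2|W| .
\end{equation}
Light jobs are handled by a single game. For heavy jobs, a \emph{main service} tries to run each job at speed $\delta_j$. When it falls short, the job is compensated with time on faster servers, called a \emph{boost}. A \emph{safety net} limits the damage at the rare times when the main service gives up. Algorithm~\ref{alg:main} summarizes the components. We define and analyze them in turn.

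\begin{algorithm}
\caption{Algorithm $\cA$, executed in every time slot}\label{alg:main}
\begin{algorithmic}[1]
\State Advance the game for the light jobs and run them accordingly
\State Advance the rehearsals of all levels $a\in[A]$; they use no servers
\State Advance the main service, using the credit fixed by completed rehearsals
\State Advance the safety net
\State Grant the boosts that are due
\State Run each heavy job according to equation~\eqref{eq:final}
\end{algorithmic}
\end{algorithm}

\textbf{Light jobs.}
Each active light job receives a vector $x_j\ge0$ over the servers on which it has positive speed, subject to $\ip{s_j}{x_j}\le2\delta_j$. These speeds are at least $1/m$, so $\|x_j\|\le2m\delta_j\le1$. We require $\sum_jx_{ij}\le C_0$, where $C_0=O(H_0)$ is twice the bound in Lemma~\ref{lem:offline}(a). Job $j$ has importance $\delta_j$, which is admissible by~\eqref{eq:vol}. It owns one account with budget $L_j/(4B)$, charged at rate $1-\ip{s_j}{x_j}/(2\delta_j)$.

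\begin{lemma}\label{lem:light}
All light jobs meet their deadlines.
\end{lemma}

\begin{proof}
The choice $x_{ij}=2\bar x_{ij}\chi_{ij}(t)$ from Lemma~\ref{lem:offline}(a) charges job $j$ at most $2^{-5H_0}L_j$. By~\eqref{eq:slack}, it is a witness.

We verify~\eqref{eq:dom}. Let $w_j$ be the weight of the running account of job $j$. The rule maximizes $\sum_j\nu_j\ip{s_j}{x_j}$ with coefficients $2Bw_j\le\nu_j\le4Bw_j$. If $j$ is charged, then its fastest server is full. Moreover, each job $j'$ on that server has $\nu_{j'}\ge\nu_j$, since otherwise shifting mass to $j$ would be better. These jobs have total mass at least $1$, and each has mass at most $2m\delta_{j'}$. Hence $\Omega\ge w_j/(4m)$.

By Lemma~\ref{lem:budget}, job $j$ receives at least $2\delta_j(L_j-2L_j/\Gamma-L_j/4)\ge p_j$ units of work.
\end{proof}

\textbf{Stages and actions.}
From now on all jobs are heavy. Put $t_{j,a}=e_j-2^{-H_a}L_j$. \emph{Stage $0$} of job $j$ is $[r_j,t_{j,0})$, and \emph{stage $a\in[A]$} is $[t_{j,a-1},t_{j,a})$.

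A job is \emph{present} if it is active and fewer than $N$ alive jobs precede it in length order. At most $N$ jobs are present at any time. By~\eqref{eq:heavy} and Markov's inequality, job $j$ is absent for at most $2L_j/\Gamma+12m^2L_j/N\le2L_j/\Lambda$ time in its window.

An \emph{action} of job $j$ is a triple $(x,z,f)$ with the following meaning.
\begin{itemize}
\item The vector $x\ge0$ over $[m]_0$ says where the job runs.
\item The number $f=1-\|x\|\ge0$ is the fraction that is left uncovered.
\item The vector $z\ge0$ is the rate at which the job earns a claim to time on fast servers. It is supported on the servers with $s_{ij}>\delta_j$ and satisfies $\|z\|\le2\Lambda$.
\end{itemize}
The \emph{null action} $(0,0,1)$ is allowed in all games below. Absent jobs take it without being charged.

Write $j'\succeq j$ if $r'_{j'}>r'_j$, or if $r'_{j'}=r'_j$ and $j'$ did not arrive before $j$. Let $\mathcal F(j)$ be the set of jobs $j'\succeq j$ with $L_{j'}\le2L_j$ that become active before $e_j$. Their windows lie in an interval of length $5L_j$, so~\eqref{eq:vol} gives
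\begin{equation}\label{eq:F}
\sum_{j'\in\mathcal F(j)}\bar x_{ij'}L_{j'}\le10L_j .
\end{equation}
In the rehearsals and the main service, all charge rates are at most $2N\Lambda$ and all budgets of job $j$ are at least $L_j/\Lambda^2$. Together with~\eqref{eq:heavy}, this shows that they are budgeting games with parameter $\Gamma$. Recall that an account is charged only while its owner is active.

\textbf{Rehearsals.}
There is one game for each level $a\in[A]$. Fix $a$ and put $H=H_{a-1}$. The \emph{tail} of job $j$ is $Z_j=[t_{j,a-1},e_j)$. Let $g_j$ be the largest integral power of $2^{H/8}$ that is at most $2^{-H/8}L_j$. Then $g_j>2^{-H/4}L_j$, so
\[
\omega_j\coloneqq|Z_j|/g_j\le2^{-3H/4}.
\]
Choose the integer $n$ with $ng_j<e_j\le(n+1)g_j$, and let
\[
P_j=[(n-3)g_j,(n-2)g_j),\qquad P'_j=[(n-2)g_j,(n-1)g_j).
\]
Both intervals lie in the last quarter of $I_j$, and $Z_j\subseteq((n-1)g_j,(n+1)g_j)$. Jobs with the same $P_j$ form a \emph{group}.

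During $P_j$, the present job $j$ takes actions with $\ip{s^-_j}{x_j}\le\ip{s^+_j}{z_j}$. Within each group we require $\sum_jx_{ij}\le2$ for $i\in[m]$. Outside $P_j$, its variables are $0$. Job $j$ owns the following accounts, where the last two exist for every $i\in[m]$.
\begin{center}
\begin{tabular}{lll}
&charge rate&budget\\\hline
(R1)&$f_j$&$L_j/\Lambda$\\
(R2)&$\omega_j\|z_j\|$&$2^{-3H/4}L_j$\\
(R3)&$\sum\omega_{j'}z_{ij'}$ over $j'\in\mathcal F(j)$&$10\cdot2^{-3H/4}L_j$\\
(R4)&$\sum\omega_{j'}x_{ij'}$ over $j'$ with $L_{j'}\le|Z_j|$ and $Z_{j'}\cap Z_j\ne\emptyset$&$6\cdot2^{-3H/4}|Z_j|$
\end{tabular}
\end{center}
Let $(\hat x_j,\hat z_j,\hat f_j)$ be the average action of $j$ over $P_j$. The \emph{credit} of $j$ for stage $a$ is $\pi_{j,a}=\ip{s_j^+}{\hat z_j}$. It is known before the stage begins, and $\ip{s^-_j}{\hat x_j}\le\pi_{j,a}$. We put $\pi_{j,0}=0$.

The next lemma shows that the rehearsed vectors $\hat x_j$ can be run during almost all of the tails on a constant number of copies.

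\begin{lemma}\label{lem:rehearse}
Each account of the rehearsal is charged at most $B$ times its budget, and $\hat f_j|Z_j|\le(B+2)2^{-3H/4}L_j/\Lambda$. For $i\in[m]$, there are functions $\chi_{ij}\colon Z_j\to[0,1]$ with $\sum_j\hat x_{ij}\chi_{ij}(t)=O(1)$ and $\int_{Z_j}(1-\chi_{ij})\le2^{-5H_a}L_j$.
\end{lemma}

\begin{proof}
We construct a witness. At time $t\in P_j$, obtain $x_j$ from $x^*_j(t)$ by moving the mass on servers with $s^-_{ij}>\Lambda u_j$ to $f_j$. Let $z_j=(\ip{s_j^-}{x_j}/u_j)\,\bar x^+_j$. If $u_j=0$, then $\ip{s_j^-}{x_j}=0$ and we take $z_j=0$. These actions are allowed.

The total shortfall of $j$ in $x^*$ is $u_jL_j$. Hence $\int f_j\le L_j/\Lambda$ and $\int z_j\le L_j\bar x^+_j$. With~\eqref{eq:F}, this verifies (R1)--(R3). The jobs counted in (R4) have their windows in an interval of length $3|Z_j|$, in which $x^*$ uses server $i$ for at most $6|Z_j|$ time. This verifies (R4). Lemma~\ref{lem:budget} now proves the first claim. The bound on $\hat f_j$ follows from (R1), the bound on absence and $\omega_j\le2^{-3H/4}$.

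For the last claim, fix $i$ and take the jobs in length order, with masses $\hat x_{ij}$ and intervals $Z_j$. Consider the jobs $j'$ up to $j$ whose tails contain a time $t\in Z_j$. Those with $L_{j'}>|Z_j|=2^{-H}L_j$ have at most $9$ different values $g_{j'}$. For each value they belong to at most two groups, so their mass is at most $36$.

The remaining jobs rehearse while $j$ is active and are counted in (R4). Since $\hat x_{ij'}|Z_{j'}|=\omega_{j'}\int x_{ij'}$, their mass integrates over $Z_j$ to at most $6B\,2^{-3H/4}|Z_j|\le2^{-H/2}|Z_j|$. So the total mass exceeds $37$ on at most a $2^{-H/2}$ fraction of $Z_j$. Apply Lemma~\ref{lem:single} with $q=40$, and note that $(2^{1-H/2})^{40}\le2^{-10H}=2^{-5H_a}$.
\end{proof}

\textbf{Main service.}
This is a single game for all stages. A present job $j$ in stage $a$ takes an action with
\begin{equation}\label{eq:service}
\ip{s^-_j-s^+_j}{x_j}\le\ip{s^+_j}{z_j}+\pi_{j,a}.
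\end{equation}
After $t_{j,A}$, it takes the null action without being charged. We require $\sum_jx_{ij}\le C_1$ for $i\in[m]$, where $C_1=O(H_0+A)$ is the number of copies used in the next proof. Job $j$ owns the following accounts, for all $a\in[A]_0$ and $i\in[m]$.
\begin{center}
\begin{tabular}{lll}
&charge rate&budget\\\hline
(S1)&$f_j$&$L_j/\Lambda$\\
(S2)&$\|z_j\|$ while $j$ is in stage $a$&$2^{-2H_a}L_j$\\
(S3)&$\sum z_{ij'}$ over the jobs $j'\in\mathcal F(j)$ that are in stage $a$&$10\cdot2^{-2H_a}L_j$
\end{tabular}
\end{center}

\begin{lemma}\label{lem:service}
Each account of the main service is charged at most $B$ times its budget.
\end{lemma}

\begin{proof}
The rehearsals do not depend on the main service, so a witness may use their outcome. Fix a job in stage $a$ and drop its index. We build its action in two steps.

First, we run its preferred vector as far as possible. For $a=0$, take the entries $\bar x_i\chi_i(t)$ from Lemma~\ref{lem:offline}(a). For $a\ge1$, take the entries $\hat x_i\chi_i(t)$ from Lemma~\ref{lem:rehearse}. In both cases $\chi_0=1$. Let $h(t)$ be the mass that the factors $\chi_i$ remove. Its integral over the stage is at most $2^{-5H_a}L$. For $a\ge1$, this part contributes at most $\pi_a$ to the left side of~\eqref{eq:service}. For $a=0$, it contributes at most $D_0(t)=\sum_i\bar x_i(1-\chi_i(t))s^+_i$, where $D_0\le u$ and $\int D_0\le2^{-5H_0}uL$. Put $D_0=0$ for $a\ge1$.

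Second, we fill the mass $h$ from the schedules of Lemma~\ref{lem:offline}(b). Let $y^k(t)$ be the job's vector in the schedule with index $k$, with the entries of shortfall above $2^{H_k}u$ set to $0$. Let $o_k=1-\|y^k\|$, so that $\int o_k\le2^{-6H_k}L$. We add
\[
h\,y^a+h\,o_a\,y^{a+1}+h\,o_ao_{a+1}\,y^{a+2}+\dots+h\,o_a\cdots o_{A-1}\,y^A .
\]
Let $D(t)$ be $D_0(t)$ plus the shortfall of this vector. Then $D\le2\Lambda u$. Since $6H_{k-1}=3H_k$, the integral of $D$ over the stage is at most
\[
\Big(2^{-5H_a}+2^{H_a}2^{-5H_a}+\sum_{k>a}2^{H_k}2^{-3H_k}\Big)uL\le2^{-2H_a}uL .
\]
Take $z=(D/u)\,\bar x^+$, or $z=0$ if $u=0$, in which case $D=0$. Then~\eqref{eq:service} holds, and $\int z\le2^{-2H_a}L\bar x^+$ over the stage. With~\eqref{eq:F}, this verifies (S2) and (S3).

The uncovered fraction is at most $o_A$ in stage $0$, and at most $o_A+\hat f$ in stage $a\ge1$. By Lemma~\ref{lem:rehearse} and~\eqref{eq:slack}, its integral over all stages is at most $L/\Lambda^6+L/(2\Lambda)$. This verifies (S1).

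Finally, the first step uses $O(H_0)$ copies for stage $0$ and $O(1)$ for each further stage. The second step uses $52(A+1)$ copies. So we have a witness, and Lemma~\ref{lem:budget} applies.
\end{proof}

\textbf{Safety net.}
The main service leaves a job uncovered for only a polynomially small part of its window. This is still too much if $\delta_j$ is very close to $1$. Let $\sigma_j=1-\delta_j$, and call $1-s_{ij}$ the \emph{gap} of server $i\in[m]_0$ for job $j$. The average gap of $j$ in $x^*$ is $\sigma_j$. Put $K=m^4$ and $M=2^{m+2}K$. We use the following result.

\begin{theorem}[Im, Moseley, Pruhs and Stein~\cite{IMPS}]\label{thm:imps}
There is a deterministic online algorithm that, given $\mu\ge4$, meets all deadlines on $O(\mu\log\log\mu)$ identical servers whenever the jobs have integral sizes, release times and deadlines and are feasible on $\mu$ identical servers.
\end{theorem}

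\begin{lemma}\label{lem:net}
One can compute online a fractional schedule $n_j(t)$ on $O(\log\log m)$ copies such that
\[
1-\ip{s_j}{n_j(t)}\le K\sigma_j+\xi_j(t),\qquad\text{where }\xi_j\ge0\text{ and }\int_{I_j}\xi_j\le\frac{2\sigma_jL_j}{K}.
\]
\end{lemma}

\begin{proof}
We first control the gaps up to $M\sigma_j$. Define the loss $c_j(i)=\min\{1-s_{ij},M\sigma_j\}$ if $1-s_{ij}>K\sigma_j$, and $c_j(i)=0$ otherwise. In $x^*$, job $j$ has total loss at most $\sigma_jL_j$ and has positive loss for at most $L_j/K$ time. By Lemma~\ref{lem:tight} with $q=2$, there is a schedule on $20$ copies with total losses at most $4\sigma_jL_j/K^2$.

Use these values as budgets in a game on $20$ copies, whose parameter is the least power of two above $MK^2$. Jobs idle before they become active, and jobs with $\sigma_j=0$ idle throughout. The game has $B(\cdot)=O(m)$. So it yields an online schedule $y_j$ with
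\[
\int_{I_j}\ip{c_j}{y_j}\le O(m)\,\sigma_jL_j/K^2\le\sigma_jL_j/K,
\]
including the loss before activation.

Next we control the larger gaps. For each nonempty $Y\subseteq[m]$, let $\gamma_{j,Y}$ be the least gap of $j$ on a server in $[m]_0\setminus Y$. Job $j$ \emph{belongs} to $Y$ if $\gamma_{j,Y}>M\sigma_j$. In that case it spends at most $\sigma_jL_j/\gamma_{j,Y}\le L_j/M$ time outside $Y$ in $x^*$. By Lemma~\ref{lem:tight} with $q=1$, this time can be reduced to $\lambda=2\sigma_jL_j/(M\gamma_{j,Y})$ on $12$ copies. Now double the time that each job spends on $Y$ in each slot, up to the full slot. This takes $24$ copies and leaves at most $\max\{2\lambda-1,0\}\le\lfloor2\lambda\rfloor$ time outside $Y$.

Hence the jobs belonging to $Y$, with windows $I_j$ and sizes $L_j-\lfloor2\lambda\rfloor$, are feasible on $24|Y|$ identical servers. Simulate the algorithm of Theorem~\ref{thm:imps} on this instance. It processes at most $C_2|Y|$ jobs at a time, where $C_2=O(\log\log m)$. Say that $j$ \emph{rests} in $Y$ if it belongs to $Y$ and is alive but not processed in this simulation. Let $G_j(t)$ be the largest $\gamma_{j,Y}$ among the sets $Y$ in which $j$ rests at time $t$, or $0$ if there is none. Then
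\[
\int_{I_j}G_j\le2^m\cdot4\sigma_jL_j/M=\sigma_jL_j/K .
\]
Let $E_j(t)\subseteq[m]_0$ be the nonempty set of servers with gap at most $\max\{G_j(t),M\sigma_j\}$. If $E_j(t)\subseteq Y\subseteq[m]$, then $\gamma_{j,Y}$ exceeds both $G_j(t)$ and $M\sigma_j$. So $j$ belongs to $Y$ and does not rest in it. At most $C_2|Y|$ jobs have this property. By Hall's theorem, every alive job can be assigned a server in $E_j(t)$ using $C_2$ copies.

Obtain $n_j(t)$ from $y_j(t)$ by moving all mass with gap above $M\sigma_j$ to this server. The claim holds with $\xi_j=\ip{c_j}{y_j}+G_j$.
\end{proof}

\textbf{Boosts.}
A boost of job $j$ consists of a window $R_j$ in the last quarter of $I_j$ and a vector $v_j$ of server times, known when $R_j$ begins. There are $2A+2$ kinds.
\begin{itemize}
\item The \emph{repayment} for stage $a\in[A]_0$ has $R_j=[t_{j,a},e_j)$. Its vector is the integral of $z_j$ over stage $a$ in the main service.
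\item The \emph{prepayment} for stage $a\in[A]$ has $R_j=P'_j$ and $v_j=|Z_j|\hat z_j$, taken from the rehearsal of level~$a$.
\item The \emph{bonus} consists of time $L_j/m^3$ on a fastest server of $j$. Its window is the last quarter of $I_j$.
\end{itemize}
Each kind has one copy of every server to itself. During $R_j$, job $j$ requests server $i$ at rate $2v_{ij}/|R_j|$. The request is granted whenever the requests of this kind for server $i$ by all jobs $j'\succeq j$ sum to at most $1$. Thus no server is overloaded.

\begin{lemma}\label{lem:boost}
Every boost receives at least $v_{ij}$ time on each server $i$. At any time, the rates granted to one job sum to at most $1$.
\end{lemma}

\begin{proof}
Fix a kind and a job $j$, and let $j'\succeq j$ have $R_{j'}\cap R_j\neq\emptyset$. The window $R_{j'}$ starts after $r'_{j'}+L_{j'}/2\ge r_j+L_{j'}/2$ and before $e_j$. So $j'\in\mathcal F(j)$. For repayments and prepayments, $v_{j'}$ was accumulated between $r'_{j'}$ and the start of $R_{j'}$, hence while $j$ was active.

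The sum of $v_{ij'}$ over all these jobs is therefore at most $10B\,2^{-2H_a}L_j$ for a repayment, by (S3). It is at most $10B\,2^{-3H_{a-1}/4}L_j$ for a prepayment, by (R3), and at most $20L_j/m$ for the bonus, by~\eqref{eq:heavy}. In all three cases it is at most $|R_j|/4$, by~\eqref{eq:slack} and because $m$ is large. So the requests of the jobs $j'\succeq j$ integrate to at most $|R_j|/2$ over $R_j$. The request of $j$ is thus granted during at least half of $R_j$, which proves the first claim.

By (S2) and (R2), the requests of one job sum to at most
\[
\sum_{a\ge0}2B\,2^{-H_a}+\sum_{a\ge1}2B\,2^{-H_{a-1}/2}+8/m^3\le1. \qedhere
\]
\end{proof}

\textbf{Feasibility.}
Let $(x_j,z_j,f_j)$ be the current action of job $j$ in the main service, and let $\tilde v_j$ be the vector of all boost rates currently granted to it. Algorithm~$\cA$ runs the job according to
\begin{equation}\label{eq:final}
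(1-\|\tilde v_j\|)\,(x_j+f_jn_j)+\tilde v_j ,
\end{equation}
until it is complete. By Lemma~\ref{lem:boost}, this is a probability vector.

\begin{lemma}\label{lem:heavy}
All heavy jobs meet their deadlines.
\end{lemma}

\begin{proof}
Fix a job and drop its index. Let $\pi(t)=\pi_a$ in stage $a$ and $\pi(t)=0$ after stage $A$. By~\eqref{eq:service} and Lemma~\ref{lem:net}, the vector $x+fn$ has speed at least $\delta-\Delta$, where
\[
\Delta=\ip{s^+}{z}+\pi+f\,(K\sigma+\xi)\ge0 .
\]
Boosts only use servers of speed at least $\delta$. So the speed of~\eqref{eq:final} is at least $\delta-\Delta+\ip{s^+}{\tilde v}$. It remains to show that $\int\ip{s^+}{\tilde v}\ge\int\Delta$.

By Lemma~\ref{lem:boost}, the repayments contribute at least $\int\ip{s^+}{z}$ to the left side. The prepayment for stage $a$ contributes at least $|Z|\pi_a$, and the stage is contained in the tail $Z$. So the prepayments cover $\int\pi$. The bonus contributes at least $\sigma L/m^3$.

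The uncovered time consists of the charge to (S1), the absent times and the final $L/\Lambda$ time units. Hence $\int f\le(B+3)L/\Lambda$, and
\[
\int f\,(K\sigma+\xi)\le\Big(\frac{K(B+3)}{\Lambda}+\frac2K\Big)\sigma L\le\frac{B+5}{m^4}\,\sigma L\le\frac{\sigma L}{m^3}.
\]
So the bonus covers the last term of $\Delta$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:upper}
Algorithm $\cA$ is a deterministic online algorithm that meets all deadlines of every instance that is feasible on $m$ unrelated servers. It uses $O(\log\log m)$ copies of each server.
\end{theorem}

\begin{proof}
The deadlines are met by Lemmas~\ref{lem:light} and~\ref{lem:heavy}. The light jobs use $C_0$ copies, the main service $C_1$, the safety net $20+C_2$ and the boosts $2A+2$. Each of these numbers is $O(\log\log m)$. All components use only the jobs released so far.
\end{proof}

\section{Lower Bound}\label{sec:lower}

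We show that Theorem~\ref{thm:upper} cannot be improved by more than a constant factor. Many jobs will compete for one slightly faster server, and the algorithm learns too late which of them need it.

Let $C\ge1$ be the number of copies and let $Q=4C$. Put $n_0=\ell_0=1$, and for $k\in[Q]$ put
\[
n_k=8C\,n_{k-1}\ell_{k-1},\qquad \ell_k=8\,n_{k-1}\ell_{k-1}^2,\qquad \epsilon_k=\frac1{4\ell_{k-1}} .
\]
Let $\epsilon_0=0$. There is one \emph{accelerator} and a set $U_Q$ of $n_Q$ further servers. For $k=Q,\dots,1$, let $U_{k-1}$ be a uniformly random subset of $U_k$ of size $n_{k-1}$. Write $U_0=\{i^*\}$.

All jobs have the deadline $T=\ell_Q$. For $k\in[Q]_0$ and $i\in U_k$, a job $(k,i)$ of size $\ell_k$ is released at time $T-\ell_k$. It has speed $1$ on server $i$, speed $1+\epsilon_k$ on the accelerator and speed $0$ elsewhere.

\begin{lemma}\label{lem:lbfeas}
For every choice of the sets $U_k$, the instance is feasible.
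\end{lemma}

\begin{proof}
If $k=0$ or $i\notin U_{k-1}$, run job $(k,i)$ on server $i$ throughout its window. For $k\ge1$, the other $n_{k-1}$ jobs of level $k$ run during $[T-\ell_k,T-\ell_{k-1})$. They take equal turns on the accelerator and use their own servers in between. Each turn lasts at least $\ell_k/(2n_{k-1})$ and yields at least $\epsilon_k\ell_k/(2n_{k-1})=\ell_{k-1}$ additional work. So these jobs are complete when level $k-1$ is released, and no server is needed twice.
\end{proof}

\begin{theorem}\label{thm:lower}
If $1\le C\le\frac18\log\log m$, then no online algorithm with $C$ copies meets all deadlines of every instance that is feasible on $m$ unrelated servers. This also holds for randomized algorithms.
\end{theorem}

\begin{proof}
The quantity $8C\max\{n_k,\ell_k\}$ is at most cubed when $k$ increases by one. So the construction has at most $(8C)^{3^{4C}}\le2^{2^{8C}}\le m$ servers. Any remaining servers have speed $0$.

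Suppose that an algorithm always meets all deadlines, and consider job $(k,i^*)$ for $k\ge1$. Before time $T-\ell_{k-1}$, the algorithm has no information about which server of $U_k$ is $i^*$. In this period the $n_k$ jobs of level $k$ share at most $C\ell_k$ accelerator time. So job $(k,i^*)$ receives at most $C\ell_k/n_k$ of it in expectation. Afterwards it receives at most $\ell_{k-1}$. The expected additional work due to the accelerator is therefore at most
\[
\epsilon_k\Big(\frac{C\ell_k}{n_k}+\ell_{k-1}\Big)=2\epsilon_k\ell_{k-1}=\frac12 .
\]
For $k=0$ it is $0$. The size of the job equals the length of its window. So the time in which it runs neither on $i^*$ nor on the accelerator is at most this additional work.

Hence each of the $Q+1$ jobs $(k,i^*)$ runs on one of these two servers for an expected time of at least $1/2$ during $[T-1,T)$. Their copies offer only $2C<(Q+1)/2$ time in this slot, a contradiction.
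\end{proof}

\section{Summary}

We determined how much spare capacity a heterogeneous data center needs in order to meet deadlines online. For $m$ unrelated servers, $\Theta(\log\log m)$ copies of each server are necessary and sufficient. No additional speed is required, and randomization changes the answer by at most a constant factor.

Our result bounds the number of servers. It does not give a competitive ratio for the operating and switching costs of~\cite{AQa}, and we leave that combination open. We did not optimize constants or running time; the safety net simulates one instance for each subset of the servers. The lower bound uses many different servers, so smaller factors may be possible when there are few server types.

\appendix
\section{Variables}\label{sec:var}

\begin{center}
\small
\begin{tabular}{|l|p{11.5cm}|}
\hline
\textbf{Variable}&\textbf{Description}\\\hline
$I_j$, $L_j$, $r'_j$&Window of job $j$, its length, and the time at which $j$ becomes active\\
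$\delta_j$, $\sigma_j$&Density $p_j/L_j$ and spare speed $1-\delta_j$\\
$s^+_{ij}$, $s^-_{ij}$&Surplus and shortfall of server $i$ relative to $\delta_j$\\
$x^*$, $\bar x_j$, $u_j$&Reference schedule, its average for job $j$, and the average shortfall\\
$H_a$, $A$, $\Lambda$&Exponent of level $a$, last level, and $2^{H_A}$\\
$\Gamma$, $B$&Parameter of a budgeting game and the factor it loses\\
$N$&Bound on the number of present jobs\\
$(x,z,f)$&Action: servers used, claim to fast servers, uncovered fraction\\
$Z_j$, $P_j$, $P'_j$&Tail, rehearsal interval and prepayment window at a fixed level\\
$\pi_{j,a}$&Credit of job $j$ in stage $a$\\
$\mathcal F(j)$&Later jobs whose boosts can interfere with those of $j$\\
$n_j$, $K$, $M$&Schedule and thresholds of the safety net\\\hline
\end{tabular}
\end{center}

\end{document}
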